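\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{thmA}{Main Theorem A}
\newtheorem*{thmB}{Main Theorem B}
\newtheorem*{thmC}{Main Theorem C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark}{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cG}{\mathcal G}
\newcommand{\fl}{\mathfrak l}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Sp}{\operatorname{Sp}}

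\title{Minimal Surfaces of Least Total Curvature in a Given Conformal Class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

This paper has two aims. The first is to find how much total curvature a complete minimal surface in $\R^3$ needs when its conformal type is prescribed, and not only its genus. For a compact Riemann surface $R$ of genus $p$, let $4\pi\delta(R)$ be the least total absolute curvature of a complete conformal minimal immersion of $R$ minus a finite set. Define $\delta(R,P)$ in the same way for immersions of $R\setminus\{P\}$. For $p\ge1$ one has $\delta(R)\ge p+1$, and Weber and Wolf \cite{WW} and Sato \cite{S} showed that equality occurs in every genus, on special hyperelliptic curves. We prove that the least value of $\delta$ on a set of conformal types of positive measure is exactly $\lfloor 5p/2\rfloor$. This number is the counterpart, for minimal surfaces, of Riemann's degree $\lfloor (p+3)/2\rfloor$ for meromorphic functions. In contrast with the classical case, $\delta(R,P)$ turns out to have no generic value.

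The second aim is to give a method for bounding the size of a family of minimal surfaces without assuming that the period problem is nondegenerate. We outline it here.

A surface with $n$ ends whose winding numbers have sum $D$ is expected to depend on $2D+n-7$ real parameters, up to similarity. This is the expected number of parameters in the polar parts of its Weierstrass forms. The moduli space $\cM_p$ has real dimension $6p-6$, and comparing the two numbers suggests the threshold $\lfloor5p/2\rfloor$. The difficulty is that the period equations are real and transcendental, and need not be independent. A surface might move in a large family while its polar parts stay fixed.

To study such a family we complexify it, treating the Weierstrass data and their complex conjugates as independent variables. The period condition then says that two algebraic cohomology classes agree under parallel transport. By the Ax--Schanuel theorem of Bakker and Tsimerman \cite{BT}, this equation remains solvable when we twist it by a general element of the algebraic monodromy group. On the other hand, conformality forces each of the two classes to move in an isotropic set. These two facts together force the flux to be fixed by the monodromy. This is carried out in \S4, and it gives

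\begin{thmB}
Let $(R_\tau,\Phi_\tau)$, with $\tau$ in an interval, be a real analytic family of Weierstrass triples of complete minimal surfaces of genus $p\ge2$ with constant polar parts. Suppose that the conformal type of $R_\tau$ is not constant, and that some $R_\tau$ is general in the sense of \S4.1. Then for all but countably many $\tau$ there are meromorphic functions $\psi=(\psi_1,\psi_2,\psi_3)$ and $u_i$, and vectors $c_i$, with
\[
\Phi_\tau=d\psi+\sum_i c_i\,\frac{du_i}{u_i}.
\]
\end{thmB}

Surfaces of this form can be counted by algebraic geometry, and the lower bound follows. To show that it is attained, we construct in \S3 surfaces of genus one and two for which the period problem is nondegenerate. In \S5 we attach copies of them to a sphere or a torus by opening nodes. We obtain

\begin{thmA}
Let $p\ge2$.
\begin{enumerate}
\item For almost every $R\in\cM_p$, every complete conformal minimal immersion of $R$ minus a finite set has total absolute curvature at least $4\pi\lfloor5p/2\rfloor$.
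\item There is a nonempty open subset of $\cM_p$ on which every $R$ has such an immersion with one end and total absolute curvature exactly $4\pi\lfloor5p/2\rfloor$.
\end{enumerate}
\end{thmA}

In (1) there is no hypothesis on the number or type of the ends, or on the flux. For a prescribed puncture the same constructions give

\begin{thmC}
Let $p\ge1$.
\begin{enumerate}
\item $\delta(R,P)\le3p$ on a dense Zariski open subset of $\cM_{p,1}$, and $\delta(R,P)\le 7p-2$ everywhere.
\item Every integer $N$ with $5p/2\le N\le3p$ is the value of $\delta(R,P)$ on a nonempty open subset of $\cM_{p,1}$. In particular the bound $3p$ is sharp.
\end{enumerate}
\end{thmC}

The closest earlier result is Pirola's theorem \cite{Pir} that every finitely punctured compact Riemann surface carries a complete minimal immersion of finite total curvature. The use of spinors with exact square in \S3 goes back to that paper and to \cite{AP}. Opening nodes is Traizet's technique \cite{Tra}, here combined with limits of spin structures as in \cite{Cor}. The isotropy of the period map is related to the Lagrangian structures found by P\'erez and Ros \cite{PR2} and, for periodic surfaces, by Ejiri \cite{Ej}. We do not settle the uniqueness of the surfaces of total absolute curvature $4\pi(p+1)$, which \cite{WW} leaves open.

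\setcounter{section}{1}
\section{Background and Notation}

\subsection{Minimal surfaces and the Weierstrass representation}
A dot denotes the complex bilinear product on $\C^3$, and $K$ is the canonical bundle.

\begin{definition}
A \emph{Weierstrass triple} on a compact Riemann surface $R$ is a nonzero $\C^3$-valued meromorphic $1$-form $\Phi$ such that $\Phi\cdot\Phi=0$, all periods of $\Phi$ on the complement of its poles are purely imaginary, and all zeros of $\Phi$ have even order.
\end{definition}

A triple has at least one pole. It has no simple pole, since the residue would be real and null. We denote the poles by $P_1,\dots,P_n$ and their orders by $d_j+1$, and we put
\[
M=R\setminus\{P_1,\dots,P_n\},\qquad D=\sum d_j,\qquad 2k=D+n .
\]
Here $k$ is an integer, because the zeros have even order. If $\Phi$ has no zeros, then $\re\int\Phi$ is a complete minimal immersion of $M$ whose ends have winding numbers $d_j$, and
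\begin{equation}\label{deg}
\text{total absolute curvature}=4\pi(p-1+k).
\end{equation}
Conversely, every complete orientable minimal surface of finite total curvature arises in this way \cite{Oss,HK}. We allow zeros because they appear in limits.

We call $\Phi$ \emph{flat} if it is a constant null vector times a scalar form. A flat triple is exact. If $\nu$ is a null vector and $\nu\cdot\Phi\equiv0$, then $\Phi$ is flat. Otherwise the divisor of $\nu\cdot\Phi$ is $2Z-\sum(d_j+1)P_j$ with $Z\ge0$, because the line $\nu^\perp$ is tangent to the conic of null directions. Hence
\begin{equation}\label{zeros}
\nu\cdot\Phi\ \text{ has at most $p-1+k$ distinct zeros.}
\end{equation}

Here is what was known about $\delta$.
\begin{itemize}
\item $\delta(R)$ is finite \cite{GK}, and at most $4p$ punctures are needed \cite{Ya}. Also $\delta(R,P)$ is finite \cite{Pir}.
\item For $p=1$, the only surface of total absolute curvature $8\pi$ is the Chen--Gackstatter surface, which lives on the square torus \cite{CG,Lop,Blo}.
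\item The minimum of $\delta$ on $\cM_p$ is $p+1$ \cite{WW,S}. For the corresponding problem with two ends, see \cite{FS,Two}.
\end{itemize}

\subsection{Spinors}
Let $S$ be a spin structure on $R$, so that $S^2=K$, and let $P\in R$. Put $V_k=H^0(S(kP))$. This space has dimension $k$ when $k\ge p$. For $s,s'\in V_k$ the form $ss'$ has no residue, so it defines a class $[ss']\in H^1(R,\C)$. We write $T_s(b)=[sb]$.

The Weierstrass triples whose only pole is $P$ are the forms
\[
\Phi=\Big(\tfrac12(s_1^2-s_2^2),\ \tfrac i2(s_1^2+s_2^2),\ s_1s_2\Big)
\]
for which $(s_1,s_2)\ne0$ is a zero of
\[
\Per(s_1,s_2)=\Big([s_1^2]-\overline{[s_2^2]},\ \re[s_1s_2]\Big)\in H^1(R,\C)\oplus H^1(R,\R);
\]
see \cite{KS}. A zero of $\Per$ on $V_k^2$ will be called a \emph{solution in $V_k$}. It is \emph{immersed} if $s_1$ and $s_2$ have no common zero as sections of $S(kP)$; then \eqref{deg} applies. It is \emph{regular} if the differential of $\Per$ is onto there. For $k\ge p$, a regular immersed solution persists on all nearby pointed curves, by the implicit function theorem. Rotations and dilations act on solutions by
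\begin{equation}\label{quat}
(s_1,s_2)\mapsto(\alpha s_1+\alpha' s_2,\ -\bar\alpha' s_1+\bar\alpha s_2),\qquad (\alpha,\alpha')\in\C^2\setminus\{0\}.
\end{equation}
This group acts simply transitively on $\C^2\setminus\{0\}$.

\subsection{Periods and Hodge theory}
We use three general results.

\smallskip\noindent\emph{Period coordinates} \cite{BCGGM}. The pairs $(R,\eta)$, where $\eta$ is a meromorphic $1$-form with zeros and poles of prescribed orders, form a smooth orbifold called a stratum. The class of $\eta$ in $H^1(R\setminus\text{poles},\text{zeros};\C)$ is a local coordinate on it. So if there are $z\ge1$ distinct zeros, the map to $H^1(R\setminus\text{poles},\C)$ is a submersion with fibers of dimension $z-1$.

\smallskip\noindent\emph{Monodromy.} Let $\mathbb V$ be an admissible, graded polarizable variation of integral mixed Hodge structure on a smooth irreducible variety $W$. An example is the first cohomology of an algebraic family of punctured curves. Fix $w_0\in W$, and let $G$ be the identity component of the Zariski closure of the monodromy group. It is defined over $\Q$. By the theorem of the fixed part, the $G$-invariant vectors form a constant mixed Hodge substructure \cite{Del,SZ}. Moreover $G$ is normal in the derived group of the generic Mumford--Tate group \cite{And}.

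\smallskip\noindent\emph{Ax--Schanuel.} Consider the algebraic bundle over $W$ whose fiber at $w$ consists of the linear isomorphisms $\mathbb V_w\to\mathbb V_{w_0}$. Parallel transport defines a flat leaf $\Lambda$ through the identity. The Zariski closure $\mathcal T$ of $\Lambda$ is a flat principal bundle, and its structure group has identity component $G$. Near a point of $\Lambda$, a flat trivialization gives coordinates $(w,\gamma)\in W\times G$ on $\mathcal T$. The connection form $\omega=d\gamma\,\gamma^{-1}$ is algebraic.

\begin{theorem}[Bakker--Tsimerman \cite{BT}; see also \cite{BCFN}]\label{AS}
Let $Y\subset\mathcal T$ be an irreducible algebraic subvariety, and let $U$ be a component of $Y\cap\Lambda$ whose projection is Zariski dense in $W$. Then $\dim Y-\dim U\ge\dim G$.
\end{theorem}

\section{From Exact Squares to Minimal Surfaces}

A spinor $s$ with $[s^2]=0$ gives the flat solution $(s,0)$. We first show how to perturb it.

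\begin{lemma}\label{perturb}
Let $k>p$, and let $s\in V_k$ satisfy $[s^2]=0$. If $T_s:V_k\to H^1(R,\C)$ is onto, there is a regular immersed solution in $V_k$.
\end{lemma}

\begin{proof}
At $(s,0)$ the differential of $\Per$ is $(a,b)\mapsto(2T_sa,\re T_sb)$, which is onto. The real subspace $\{b:\re T_sb=0\}$ spans $V_k$ over $\C$, and $S(kP)$ has no base points. So this subspace contains a section $b$ that vanishes at no zero of $s$. There is a curve of solutions $(s+O(\epsilon^2),\,\epsilon b+O(\epsilon^2))$. For small $\epsilon\ne0$ they are regular and immersed.
\end{proof}

\begin{lemma}\label{squares}
The following statements hold for every spin structure, outside a proper algebraic subset of the indicated moduli space $\cM$.
\begin{enumerate}
\item[(a)] Let $\cM=\cM_{p,1}$ with $p\ge1$. There is a nonzero $s\in V_{2p+1}$ with $[s^2]=0$. Every such $s$ has a pole of order exactly $2p+1$, and $T_s$ is onto.
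\item[(b)] Let either
\[
\cM=\cM_2,\ \ C=0,\ \ k=4,\qquad\text{or}\qquad \cM=\cM_{1,m},\ \ C=3\textstyle\sum_{i=1}^m Q_i,\ \ k=3m+2,
\]
where $Q_1,\dots,Q_m$ are the marked points and $m\ge1$. Put $V(P)=H^0(S(kP-C))$, which has dimension $2p$. There are $P\notin C$ and a nonzero $s\in V(P)$ with $[s^2]=0$. The zeros of $s$ as a section of $S(kP-C)$ are simple and differ from $P$ and the $Q_i$. The map $(P,s)\mapsto[s^2]$ is a submersion at this point.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), existence holds because $2p$ quadrics in $\mathbb P^{2p}$ have a common point. In (b), the spaces $V(P)$ form a vector bundle $V$ over $R$. Filtering by the order of the pole at $P$ gives
\[
\deg V=\sum_{j=1}^k\deg\big(S(-C)\otimes K^{-j}\big)=-k^2(p-1)-k\deg C\ne0 .
\]
The periods of $s^2$ are $2p$ sections of $\mathcal O(2)$ on the $2p$-dimensional variety $\mathbb P(V)$. Their intersection number is $-4^p\deg V\neq0$, so they have a common zero.

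Let $z$ be the number of distinct zeros of the form $s^2$. In the three cases $z$ is at most $3p$, $5$ and $m+2$, respectively. Thus $z\le\dim\cM+2$, with equality only if the pole and the zeros are as asserted. By \S2.3, exact forms with $z$ zeros depend on $z-2$ parameters up to scale. The form determines the point of $\cM$ up to finitely many choices. So equality holds outside a proper algebraic subset.

Near such an $s$, the space of all data (the point of $\cM$, $P$, $S$ and $s$) is locally the stratum of $s^2$. On it the map $[s^2]$ is a submersion, so its zero set is smooth. By generic smoothness, this zero set maps submersively to $\cM$ over a dense Zariski open set. Over that set, $[s^2]$ is therefore a submersion on each fiber as well.
\end{proof}

\begin{proof}[Proof of Main Theorem C(1)]
The bound $3p$ follows from Lemmas \ref{perturb} and \ref{squares}(a) and formula \eqref{deg}.

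Now let $(R,P)$ be arbitrary. There is still a nonzero $s\in V_{2p+1}$ with exact square. Let $k_0\le2p+1$ be the order of its pole, and let $Z$ be its divisor of zeros, of degree $p-1+k_0$. Put $k=6p-1$ and $l=k+k_0$. Multiplication by $s$ maps $V_k$ onto $H^0(K(lP-Z))$.

Since $l\ge2p$, every class in $H^1(R,\C)$ is represented by some $\eta\in H^0(K(lP))$. The divisor $(l-1)P-2Z$ has degree at least $2p-1$. Hence there is $f\in H^0(\mathcal O((l-1)P))$ that agrees along $2Z$ with local primitives of $\eta$. Then $\eta-df$ vanishes on $Z$. So $T_s$ is onto on $V_k$, and Lemma \ref{perturb} gives $\delta(R,P)\le p-1+k=7p-2$.
\end{proof}

In case (b) of Lemma \ref{squares}, the kernel of $T_s$ on $V(P)$ is $\C s$. Its image is therefore a hyperplane $\beta^\perp$ for the intersection form $\langle\ ,\ \rangle$. Here the position of the real structure of $H^1(R,\C)$ matters. The next lemma allows us to assume that this position is general.

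\begin{lemma}\label{realstr}
Let $\mathcal H$ be a smooth irreducible variety that carries a family of curves and is dominant and generically finite over $\cM_2$ or $\cM_{1,m}$. Let $A$ be a finite collection of regular functions on $\mathcal H$ and algebraic sections of the bundle $H^1(R,\C)$, written in a flat frame over a ball. Let $\Sp(2p,\C)$ act on the sections and fix the functions. If a polynomial $\mathcal F$ satisfies $\mathcal F(A,\bar A)=0$ on an open subset of the ball, then $\mathcal F(\gamma A,\bar A)=0$ on the ball for all $\gamma\in\Sp(2p,\C)$.
\end{lemma}

\begin{proof}
The function $\mathcal F(A(h),\overline{A(h')})$ is holomorphic in $h$, antiholomorphic in $h'$, and zero on an open part of the diagonal. So it vanishes identically. Continuing in $h$ along loops gives the claim for $\gamma$ in the monodromy group. That group has finite index in $\Sp(2p,\Z)$, so it is Zariski dense.
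\end{proof}

We take for $\mathcal H$ a dominant component of the space of data in Lemma \ref{squares}(b), up to the scale of $s$. After passing to a finite cover of a Zariski open set, we may choose algebraically $s$, $\beta$, the zeros of $s$, and frames of the bundles involved. The collection $A$ records $s$, $\beta$, the classes of all products of sections, and the finitely many linear functionals used below. Thus a polynomial inequality that holds for some $(\gamma A,\bar A)$ holds for $(A,\bar A)$ on a dense open set. In particular we may assume in both cases that
\begin{equation}\label{beta}
\langle\beta,\bar\beta\rangle\ne0 .
\end{equation}
Then $\re T_s:V(P)\to H^1(R,\R)$ is onto.

\begin{proposition}\label{genus2}
For every $R$ in some nonempty open subset of $\cM_2$, there are $P$, $S$ and a regular immersed solution in $V_4$ whose Gauss map $s_1/s_2$ is unbranched at $P$.
\end{proposition}

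\begin{proof}
Take $(P_0,s)$ from Lemma \ref{squares}(b). Then $V_4=\C s\oplus V_3$, and $T_s:V_3\to\beta^\perp$ is an isomorphism. Define a quadratic map $\Gamma$ on $\beta^\perp$ by $\Gamma(T_sb)=[b^2]$. On the plane $B=\{\beta,\bar\beta\}^\perp$ consider the quadratic forms
\[
q(x)=\langle\bar\beta,\Gamma(x)\rangle,\qquad q'(x)=\overline{q(\bar x)} .
\]
We claim that the data can be chosen, over an open set of curves, so that
\begin{enumerate}
\item[(i)] evaluation at each zero of $s$, and the coefficient of the pole of order three at $P_0$, are nonzero functionals on $T_s^{-1}B\cap V_3$;
\item[(ii)] $q$ and $q'$ are linearly independent.
\end{enumerate}
By Lemma \ref{realstr} we may check this after moving $(\beta,T_s,\Gamma)$ by a general $\gamma$, while leaving their conjugates in place. Then $v=\gamma^{-1}\bar\beta$ is a general vector. The functionals in (i) are nonzero on $V_3$, since $S(4P_0)$ has no base points and $\dim V_2=2$. So they are nonzero on a general plane, which gives (i).

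Suppose that $\langle v,\Gamma(x)\rangle=0$ for general $v$ and all $x\in\beta^\perp\cap v^\perp$. By continuity this holds whenever $x\in\beta^\perp$ and $\langle v,x\rangle=0$. Hence $\Gamma(x)\in\C x$, and all products of elements of $V_4$ have their classes in $\beta^\perp$. But $S(4P_0)$ has degree $2p+1$, so these products span $H^0(K(8P_0))$ \cite{Mum}. That space maps onto $H^1(R,\C)$, a contradiction. So $q\ne0$ for general $\gamma$, and in the same way $q'\ne0$.

Now compose $\gamma$ with an element of $\operatorname{SL}(B)$, extended by the identity on $B^\perp$. This moves $q$ and leaves $q'$ fixed. No line of quadratic forms is invariant under $\operatorname{SL}(B)$, so (ii) can be achieved. The claim is proved.

We solve $\Per=0$ near $(P_0,s,0)$ with $P$ as an additional unknown. We fix the leading coefficient of $s_1$, and require $s_2\in H^0(S(3P))$. The map $(P,s_1)\mapsto[s_1^2]$ is then a local biholomorphism. By \eqref{beta}, $\Per$ is a submersion. Its zero set is a real analytic surface, parametrized by small imaginary $x\in B$, on which
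\[
s_2=T_s^{-1}x+O(|x|^2),\qquad (P,s_1)=(P_0,s)+O(|x|^2).
\]
Pair the equation $[s_1^2]=\overline{[s_2^2]}$ with $\beta$. In a local coordinate this gives
\[
c\,(P-P_0)=\overline{q(x)}+O(|x|^3),\qquad c\ne0 .
\]

By (ii), the real and imaginary parts of $q$ are independent binary quadratic forms, so their Jacobian is not identically zero. Hence, at small $x\ne0$ on a general ray, $P$ is a local coordinate on the surface of solutions. This means that $\Per$ is a submersion there with $P$ held fixed. By (i), on a general ray $s_1$ and $s_2$ have no common zero, and $s_2/s_1$ has a simple zero at $P$.
\end{proof}

\section{Deformations with Constant Polar Parts}

Throughout this section $p\ge2$.

\subsection{General curves}
We call $R$ \emph{general} if it has the following four properties.
\begin{enumerate}
\item[(G1)] The Mumford--Tate group of $H^1(R)$ is $\operatorname{GSp}(2p)$, and the Jacobian of $R$ is not isogenous to that of the conjugate surface $\bar R$.
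\item[(G2)] $h^0(A)\,h^0(K-A)\le p$ for every divisor $A$.
\item[(G3)] Every nonzero form $d\psi+c\,du/u$, with $\psi,u$ meromorphic and $c\in\C$, has at least $3p-2$ distinct zeros. If it is exact, it has at least $3p-1$.
\item[(G4)] For nonzero meromorphic functions $u_1,\dots,u_\rho$, the space $\sum_i H^0(K)\,du_i/u_i$ contains no nonzero holomorphic quadratic differential.
\end{enumerate}

\begin{lemma}\label{general}
Each of these properties holds outside a countable union of proper closed real analytic subsets of Teichm\"uller space.
\end{lemma}

\begin{proof}
The first part of (G1) is standard. The second part fails where a rational automorphism of $H^1$ takes $H^{1,0}$ to $H^{0,1}$. For a given automorphism this cannot happen on an open set, since $H^{1,0}$ varies holomorphically and is not constant. Property (G2) is the Brill--Noether theorem \cite{ACGH}.

The forms in (G3) make up countably many constructible families, and the absolute period class of each lies on a rational line. By \S2.3, those with $z$ zeros depend on at most $z-1$ parameters up to scale, and the exact ones on at most $z-2$. A family that dominates $\cM_p$ has at least $3p-3$ parameters.

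For (G4), fix integers $a_{ij}$. Consider the algebraic subset of $\cM_{p,n}$ on which each $\sum_ja_{ij}P_j$ is the divisor of a function $u_i$. Outside a proper subvariety of $\cM_p$, every point of this set lies on a smooth stratum that maps submersively to $\cM_p$. So every Kodaira--Spencer class in $H^1(K^{-1})$ lifts to a class $\kappa\in H^1(K^{-1}(-\sum P_j))$ tangent to the stratum.

The forms $du_i/u_i$ have constant periods along the stratum, so $\kappa\cdot du_i/u_i=0$ in $H^1(\mathcal O)$. Hence $\kappa$ annihilates the space in (G4). A holomorphic quadratic differential in that space is then annihilated by all of $H^1(K^{-1})$, so it is zero.
\end{proof}

From now on, ``general'' means outside the countable union given by this lemma. On a real analytic arc through a general curve, all but countably many points are general.

\subsection{Elementary triples}
We call a triple \emph{elementary} if
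\[
\Phi=d\psi+\sum_{i=1}^\rho c_i\,\frac{du_i}{u_i},\qquad c_i\in\C^3,
\]
where $\psi$ and the $u_i$ are meromorphic on $R$, and the $u_i$ have no zeros or poles on $M$. We take $\rho$ as small as possible. Then the divisors of the $u_i$ are linearly independent.

\begin{proposition}\label{elem}
An elementary Weierstrass triple on a general curve has $2k\ge3p+1$.
\end{proposition}

\begin{proof}
Suppose first that $\rho\le2$. Choose a null vector $\nu$ with $\nu\cdot\Phi\not\equiv0$, and with $\nu\cdot c_1=0$ if $\rho>0$. This is possible because flat triples have $\rho=0$. By \eqref{zeros} and (G3), we get $2k\ge4p$ if $\rho\le1$, and $2k\ge4p-2$ if $\rho=2$. This suffices unless $p=\rho=2$.

Now suppose that $\rho\ge2$. Choose two general linear combinations $\eta_1,\eta_2$ of the forms $du_i/u_i$. Regarded as sections of $K(\sum P_j)$, they have the same common zeros as the whole system. So the polar divisor $A$ of $\eta_1/\eta_2$ satisfies $h^0(A)\ge\rho$. The kernel of the map $(\theta_1,\theta_2)\mapsto\theta_1\eta_1+\theta_2\eta_2$ on $H^0(K)^2$ has dimension $h^0(K-A)$, which is at most $p/\rho$ by (G2). By (G4), the image injects into $H^0(K^2(\sum P_j))/H^0(K^2)$, which has dimension $n$. Therefore
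\[
n\ge2p-p/\rho .
\]
If $\rho\ge3$, this gives $2k\ge2n\ge10p/3>3p$.

It remains to exclude $p=\rho=2$ with $2k\le6$. In that case $n=3$ and all $d_j=1$. Since $h^0(P_1+P_2+P_3)=2$, we have $d\psi=\nu\,d\psi_0$ for a scalar function $\psi_0$ and a vector $\nu\ne0$. The first two Laurent coefficients of $\Phi\cdot\Phi=0$ show that $\nu$ is null and orthogonal to every residue. So $\nu\cdot c_i=0$ for all $i$, and $\nu\cdot\Phi\equiv0$. Then $\Phi$ is flat, contradicting $\rho=2$.
\end{proof}

\subsection{Isotropy of the period map}
A family has \emph{constant polar parts} if there are local coordinates $t_j$ at the poles, varying analytically with the family, in which the polar parts of $\Phi$ do not vary. Put
\[
H=H^1(M,\C),\qquad H_0=H^1(R,\C)\subset H.
\]
Let $\Omega$ be the symplectic form on $H_0\otimes\C^3$ given by the intersection form and the dot product. In a family with constant polar parts the residues are constant, so the derivatives of $[\Phi]\in H\otimes\C^3$ lie in $H_0\otimes\C^3$. The next lemma does not use the period condition.

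\begin{lemma}\label{isotropy}
In a holomorphic family of $\C^3$-valued meromorphic forms with $\Phi\cdot\Phi=0$ and constant polar parts, any two derivatives of $[\Phi]$ at the same point are $\Omega$-orthogonal.
\end{lemma}

\begin{proof}
Trivialize the family smoothly so that the coordinates $t_j$ do not vary near the poles. Two derivatives $\dot\Phi$ and $\Phi'$ are then smooth closed forms on the compact surface, and their pairing is $\int_R\sum_i\dot\Phi_i\wedge\Phi'_i$.

Away from the zeros and poles, write $\Phi=\nu\theta$ locally, with $\nu$ a null vector function and $\theta$ a scalar form. The derivatives are $\dot\nu\theta+\nu\dot\theta$ and $\nu'\theta+\nu\theta'$. Since $\nu\cdot\nu=\nu\cdot\dot\nu=\nu\cdot\nu'=0$ and $\theta\wedge\theta=0$, the integrand vanishes.
\end{proof}

\subsection{Proof of Main Theorem B}
The proof has five steps.

\smallskip\noindent\emph{Step 1. Complexification.} Let $\mathcal V$ be the algebraic variety whose points consist of a pointed curve with level three structure, jets of local coordinates at the marked points, and a null form with the given polar parts. Define $\mathcal V'$ in the same way for the polar parts of $(\bar R_\tau,-\bar\Phi_\tau)$. The real analytic arc
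\[
\tau\mapsto\big((R_\tau,\Phi_\tau),(\bar R_\tau,-\bar\Phi_\tau)\big)\in\mathcal V\times\mathcal V'
\]
extends holomorphically in $\tau$. Its Zariski closure is irreducible. Let $W$ be the smooth part of this closure.

For all but countably many real $\tau_0$, the corresponding point lies in $W$ and $R_{\tau_0}$ is general. Fix such a $\tau_0$ as base point, and let $\Delta$ be a small complex disk around it. The image of $\Delta$ is Zariski dense in $W$.

The first cohomology groups of the two punctured curves form a variation $\mathbb V$ on $W$. Since $M$ and $\bar M$ are the same smooth surface, its fiber at $\tau_0$ is $H\oplus H$. The two null forms give algebraic sections $\Pi_1,\Pi_2$ of the two summands tensored with $\C^3$. The period condition says that $[\Phi_\tau]=[-\bar\Phi_\tau]$ for real $\tau$. So, in the flat trivialization,
\begin{equation}\label{match}
\Pi_1=\Pi_2\quad\text{on }\Delta .
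\end{equation}

\smallskip\noindent\emph{Step 2. The monodromy.} The group $G$ of \S2.3 preserves each copy of $H_0$ and acts trivially on each $H/H_0$. By (G1), its image in each $\Sp(H_0)$ is a connected normal subgroup. This image is not trivial, by the theorem of the fixed part and Torelli's theorem. Hence it is all of $\Sp(H_0)$.

We claim that $G$ maps onto $\Sp(H_0)\times\Sp(H_0)$. Otherwise the Lie algebra of its image is the graph of an automorphism of $\mathfrak{sp}(H_0)$, and every such automorphism is inner. The $G$-maps between the two copies of $H_0$ would then form a rational Hodge structure of rank one and weight zero. This would give an isogeny excluded by (G1).

By Levi's theorem, $\operatorname{Lie}G$ contains a subalgebra $\fl$, defined over $\R$, that maps isomorphically onto $\mathfrak{sp}(H_0)\oplus0$. Fix any such $\fl$. It is simple and acts nilpotently on the second copy of $H$, so it acts trivially there.

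\smallskip\noindent\emph{Step 3. Twisting the period condition.} Lift $\Delta$ to a disk $\hat\Delta$ in the leaf $\Lambda$, passing through the identity. Let $Y\subset\mathcal T$ be the Zariski closure of $\hat\Delta$. By \eqref{match}, the two regular maps $\gamma_1\Pi_1$ and $\gamma_2\Pi_2$ agree on $Y$. Call their common value $F$. It lies in a fixed coset of $H_0\otimes\C^3$ in $H\otimes\C^3$.

Let $Y^\circ$ be the Zariski open set on which $Y$ is smooth and $\omega|_{TY}$ has its maximal rank $r$. Near a point of $\hat\Delta\cap Y^\circ$, the set $Y\cap\Lambda$ contains a manifold of dimension $\dim Y-r$ that contains a piece of $\hat\Delta$. Its projection is Zariski dense in $W$. Theorem \ref{AS} gives $r=\dim G$. Thus $\omega$ maps every tangent space of $Y^\circ$ onto $\operatorname{Lie}G$.

For $i=1,2$ we have $dF-\omega_iF=\gamma_i\,d\Pi_i$. Let $e,e'$ be tangent to $Y^\circ$ at a point of $\hat\Delta$, and suppose that $\omega(e)=\xi$ and $\omega(e')=\zeta$ lie in $\fl$. Lemma \ref{isotropy}, applied to the two factors, gives
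\[
\Omega\big(dF(e)-\xi F,\ dF(e')-\zeta F\big)=0,\qquad \Omega\big(dF(e),dF(e')\big)=0 .
\]
Subtracting, we obtain
\begin{equation}\label{key}
\Omega(\xi F,\zeta F)=\Omega(dF(e),\zeta F)+\Omega(\xi F,dF(e')).
\end{equation}

\smallskip\noindent\emph{Step 4. The flux is fixed by $\fl$.} We have $H=H_0\oplus H^{\fl}$, and this splitting is defined over $\R$. Write accordingly $F=f+F_0$, where $f\in H_0\otimes\C^3$ and $F_0$ is constant and fixed by $\fl$. For $\zeta\in\fl$ put $h_\zeta=\Omega(f,\zeta f)$. This is a regular function on $Y$, and $dh_\zeta=2\Omega(dF,\zeta F)$.

In \eqref{key}, first take $e$ tangent to $\hat\Delta$, so that $\xi=0$. It follows that $h_\zeta$ is constant on $\hat\Delta$. By Zariski density it is constant on $Y$. The right side of \eqref{key} therefore vanishes for all $\xi,\zeta\in\fl$, and so
\[
\Omega(f,[\xi,\zeta]f)=-2\,\Omega(\xi f,\zeta f)=0 .
\]
Since $\fl=[\fl,\fl]$, we get $h_\zeta=0$ on $Y$ for every $\zeta\in\fl$.

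At $\tau_0$ the class $F$ is purely imaginary, and hence so is $f$. Let $\zeta$ be the element of $\fl$ that acts on $H_0$ as the Hodge star. Then $h_\zeta$ is, up to sign, the squared Hodge norm of $f$. So $f=0$, that is, $\fl$ annihilates $[\Phi_{\tau_0}]$.

\smallskip\noindent\emph{Step 5. Conclusion.} Step 4 applies to every $G(\R)$-conjugate of $\fl$. These conjugates span an ideal of $\operatorname{Lie}G$. The subspace of $H$ annihilated by this ideal is $G$-stable and meets $H_0$ only in $0$. Since $G$ acts trivially on $H/H_0$, it fixes this subspace pointwise. Hence $[\Phi_{\tau_0}]\in H^G\otimes\C^3$.

By the theorem of the fixed part, $H^G$ is a mixed Hodge substructure. It meets $H_0$ trivially, so it has type $(1,1)$. Its integral classes are therefore represented by meromorphic forms with at most simple poles at the $P_j$. These are the forms $du/(2\pi i\,u)$, with $u$ meromorphic on $R$ and without zeros or poles on $M$. Thus $\Phi_{\tau_0}$ is elementary. \qed

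\subsection{Counting polar parts}

\begin{theorem}\label{lower}
For almost every $R\in\cM_p$, every Weierstrass triple on $R$ has $2k\ge3p+1$.
\end{theorem}

\begin{proof}
Suppose not. The triples with given orders of zeros and poles form a semianalytic set, which is a countable union of real analytic manifolds. By Sard's theorem, for some choice of orders with $2k\le3p$, one of these manifolds maps submersively to Teichm\"uller space at some point. So there is a real analytic family of such triples over a ball $\cU$ in Teichm\"uller space. By Proposition \ref{elem} we may shrink $\cU$ so that none of them is flat.

Below we define a real analytic map $J$ from $\cU\times\cG$ to a space of polar parts. Here $\cG$ is a group of similarities and coordinate changes, and $J$ records the polar parts of the transformed triple. After shrinking $\cU$, the map $J$ has constant rank. We shall show that
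\begin{equation}\label{count}
\operatorname{rank}J-\dim(\cG\text{-orbit})\le2(D+n)-7
\end{equation}
at every point, with all dimensions real.

This will finish the proof. Indeed, the right side of \eqref{count} is less than $6p-6$. So a fiber of $J$ through a general curve contains a real analytic arc along which the curve varies. By Main Theorem B, that arc contains an elementary triple on a general curve. This contradicts Proposition \ref{elem}.

\smallskip
\emph{The case $n\ge2$.} The polar part at an end has the form $\sum_{l=0}^da_l\,t^{l-d-1}dt$, where
\[
a_0\ne0,\qquad a_d\in\R^3,\qquad \sum_{i+j=l}a_i\cdot a_j=0\quad(0\le l\le d).
\]
The null vector $a_0$ determines the limit normal. Given the earlier coefficients, each $a_l$ with $0<l<d$ ranges over a complex affine plane. The residue $a_d$ ranges over a real line parallel to the normal. So the polar parts at all the ends form a manifold $\cP$ of dimension $4D+n$. The limit normals define a submersion $\cP\to(S^2)^n$.

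Let $\cG$ consist of the rotations, the dilations, and the $d_j$-jets of coordinate changes at each end. The coordinate changes fix the normals and residues. They have orbits of dimension $2D$, because a vector field vanishing to order $e\le d$ changes $\Phi$ by a form with a pole of order $d+2-e$. The image of $J$ lies in the set where the residues have sum zero. After shrinking $\cU$, one of two alternatives holds throughout.

If the normals are not all parallel, the sum of the residues is a map of rank at least two on $\cP$ near the image, and the orbits have dimension at least $2D+3$. The left side of \eqref{count} is then at most $2D+n-5$.

If the normals are all parallel, this imposes $2(n-1)$ conditions, and the sum of the residues imposes at least one more. The orbits have dimension at least $2D+2$. The left side of \eqref{count} is then at most
\begin{equation}\label{parallel}
2D-n-1 .
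\end{equation}
Since $n\ge2$, both bounds imply \eqref{count}.

\smallskip
\emph{The case $n=1$.} Now there is no residue. We can rotate the surface and choose $t$, analytically over $\cU$, so that the leading coefficient is a multiple of $(1,i,0)$ and $\Phi_1-i\Phi_2=d(t^{-D})$. The polar part of $\Phi_3$ is then $d\big(\sum_{l=1}^{D-1}h_lt^{-l}\big)$. Here $h\ne0$, because $\Phi$ is not flat.

The polar part of $\Phi_1+i\Phi_2=-\Phi_3^2/(\Phi_1-i\Phi_2)$ is determined by $h$, and the vanishing of its residue says that
\[
\sum_l l(D-l)\,h_lh_{D-l}=0 .
\]
So $h$ lies in a manifold of dimension $2D-4$. Let $\cG=\C^*$ act by rescaling $t$ and restoring the normalization with a similarity. The action is $h_l\mapsto|\lambda|^D\lambda^{-l}h_l$, and its orbits have dimension two. The left side of \eqref{count} is at most $2D-6$, as required.
\end{proof}

\begin{proof}[Proof of Main Theorem A(1)]
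We may assume that the total curvature is finite. By Theorem \ref{lower}, the integer $p-1+k$ is at least $(5p-1)/2$, and hence at least $\lfloor5p/2\rfloor$. Now use \eqref{deg}.
\end{proof}

\section{Opening Nodes}

\subsection{Tails and spines}
A \emph{tail} is a pointed curve $(R_i,P_i)$ of genus $p_i$, together with an integer $k_i$, such that
\begin{enumerate}
\item[(T1)] for some spin structure there is a regular immersed solution in $V_{k_i}$;
\item[(T2)] for no spin structure is there a nonzero solution in $V_{k_i-1}$.
\end{enumerate}

\begin{lemma}\label{tails}
There are tails with $(p_i,k_i)=(1,3)$ and with $(p_i,k_i)=(2,4)$. In the second case the Gauss map may be taken unbranched at $P_i$.
\end{lemma}

\begin{proof}
In genus two, combine Proposition \ref{genus2} with Theorem \ref{lower}.

In genus one, take a torus that is not square and to which Lemma \ref{squares}(a) applies. Then (T1) follows from Lemma \ref{perturb}. Consider a nonzero solution in $V_2$. If $s_1/s_2$ is not constant, it has degree two, so the solution is immersed with total absolute curvature $8\pi$. This forces the torus to be square \cite{Lop,Blo}. If $s_1/s_2$ is constant, a rotation makes $s_2=0$. Then $s_1\in V_2$ has exact square, contrary to Lemma \ref{squares}(a).
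\end{proof}

We use only the tails of this lemma. We attach $m$ of them to a \emph{spine} $R_0$ at distinct points $Q_1,\dots,Q_m$. The spine has a further point $P$ and a spin structure $S_0$. Put
\[
L_0=S_0\Big(kP-\sum(k_i-1)Q_i\Big),\qquad L_0'=L_0\Big(\sum Q_i\Big).
\]
We consider two kinds of spine, each with a section $s\in H^0(L_0)$.
\begin{enumerate}
\item[(I)] $R_0$ is a sphere and $k=1+\sum(k_i-1)$. Then $L_0$ is trivial, and $s$ is a nonzero section.
\item[(II)] $R_0$ is a torus, all the tails have genus two, and $k=3m+2$. The points $P,Q_i$ and the section $s$ are those of Lemma \ref{squares}(b), chosen so that \eqref{beta} holds. In this case $P$ will be allowed to vary.
\end{enumerate}

We now choose a solution on the nodal curve. On each tail take a solution $(s_1^i,s_2^i)$ as in Lemma \ref{tails}, rotated so that $s_2^i\in V_{k_i-1}$. We also need a section $b\in H^0(L_0')$. In local coordinates $x_i$ at $Q_i$ and $y_i$ at $P_i$, write
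\begin{align*}
(s_1^i)^2&=(a_i\,y_i^{-2k_i}+\cdots)\,dy_i, & s_2^i/s_1^i&=\mu_iy_i+\cdots,\\
s^2&=(a_i'\,x_i^{2k_i-2}+\cdots)\,dx_i, & b/s&=\mu_i'/x_i+\cdots .
\end{align*}

\begin{lemma}\label{matching}
The data can be chosen so that $a_i=-a_i'$, $\mu_i=\mu_i'$ and $\re[sb]=0$, and so that $b$ vanishes at no zero of the section $s$ of $L_0$.
\end{lemma}

\begin{proof}
The equation $a_i=-a_i'$ is achieved by \eqref{quat} with $\alpha'=0$. In case (I) the $\mu_i'$ can be prescribed freely, and the remaining conditions are empty.

In case (II), the map $T_s$ is onto on $H^0(L_0')$. Indeed, a translation of the torus turns a variation of $(P,s)$ into a variation that fixes $P$ and moves the $Q_i$. The derivative of the latter lies in $H^0(L_0')$, so the claim follows from Lemma \ref{squares}(b). The bundle $L_0'$ has no base points. As in Lemma \ref{perturb}, we can choose $b$ with $\re[sb]=0$ that is nonzero at the zeros of $s$ and at the $Q_i$.

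Now $\mu_i$ and $\mu_i'$ are both nonzero. Replacing $y_i$ by $y_i/\lambda$ and then restoring $a_i$ multiplies $\mu_i$ by $|\lambda|(\lambda/|\lambda|)^{2-2k_i}$. This factor takes every nonzero value.
\end{proof}

\subsection{The family of curves}
Open the nodes by the equations $x_iy_i=\tau$. This gives a smooth complex surface $\cX$, fibered over a disk, whose central fiber is $X_0=R_0\cup\dots\cup R_m$. The other fibers $X_\tau$ are smooth, and $H_1(X_\tau)=\bigoplus_{i\ge0}H_1(R_i)$. The point $P$ defines a section. Let $K_{\cX}$ be the relative dualizing sheaf, and consider line bundles $\cL$ with
\[
\cL^2=K_{\cX}\Big(2kP-\sum_{i\ge1}(2k_i-1)R_i\Big).
\]
The right side restricts to $K(2k_iP_i)$ on the $i$th tail and to $L_0^2$ on the spine. It thus has even degree on each component. Since $\cX$ retracts onto $X_0$, square roots exist. They form a torsor under $H^1(\cX,\Z/2)$, which restricts isomorphically to every fiber.

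So the choices of $\cL$ correspond to the choices of spin structures $S_i$ on the components. They also correspond to the spin structures $S$ on $X_\tau$, by $\cL|_{X_\tau}=S(kP)$. The restriction of $\cL$ to the $i$th tail is $L_i=S_i(k_iP_i)$.

Put $\cL'=\cL(-R_0)$. It restricts to $L_i(-P_i)$ on the tails and, after division by $\tau$, to $L_0'$ on the spine. There are exact sequences
\begin{gather*}
0\to\textstyle\bigoplus L_i(-P_i)\to\cL|_{X_0}\to L_0\to0,\\
0\to L_0\to\cL'|_{X_0}\to\textstyle\bigoplus L_i(-P_i)\to0 .
\end{gather*}
The outer terms have vanishing $H^1$, for reasons of degree. Hence the spaces of sections of $\cL$ and of $\cL'$ on the fibers form vector bundles near $\tau=0$. In case (II) the whole construction depends holomorphically on $P$.

\subsection{The period problem near the nodal curve}

\begin{proposition}\label{glue}
For small $\tau>0$ there is an immersed solution in $V_k$ on $X_\tau$. In case (I) it is regular. In case (II), $\Per$ is a submersion at this solution when $P$ is included among the variables.
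\end{proposition}

\begin{proof}
We look for a section $s_1$ of $\cL$ and a section $s_2$ of $\cL'$ on $X_\tau$. Away from the nodes, write $s_2=\tau b$ near the spine. Near the $i$th tail, a product of two sections is $\tau^{2k_i-1}$ times a form that depends holomorphically on $\tau$. At $\tau=0$ this form is the product of the restrictions to $R_i$.

Since $\tau$ is real, we may divide the period equations on the $i$th tail by $\tau^{2k_i-1}$. On the spine we divide the second equation by $\tau$. The equations there become
\[
[s_1^2]-\tau^2\,\overline{[b^2]}=0,\qquad\re[s_1b]=0 .
\]
The resulting system is real analytic at $\tau=0$, where it reads
\begin{equation}\label{limit}
[s_1^2]=0\ \text{ on }R_0,\qquad \Per(s_1^i,s_2^i)=0\ \text{ on }R_i,\qquad \re[s_1b]=0\ \text{ on }R_0 .
\end{equation}
The conditions $a_i=-a_i'$ and $\mu_i=\mu_i'$ say that the sections in Lemma \ref{matching} fit together at the nodes, after a possible change of sign of the pair on each tail. So they solve \eqref{limit}.

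The linearization of \eqref{limit} is triangular, and each of its three blocks is onto.
\begin{itemize}
\item The first equation involves only $s_1|_{R_0}$ and $P$. It is empty in case (I), and a submersion in case (II) by Lemma \ref{squares}(b).
\item With those variables fixed, $(s_1^i,s_2^i)$ can be varied freely in $V_{k_i-1}^2$. This space is complementary in $V_{k_i}^2$ to the tangent space of the orbit of \eqref{quat}, on which $\Per$ vanishes. So the second block is onto, by (T1).
\item With the tails fixed as well, $b$ can be varied freely in $H^0(L_0)$. The third equation is empty in case (I), and its linearization is onto in case (II) by \eqref{beta}.
\end{itemize}

The implicit function theorem gives solutions for small $\tau$, at which the linearization is still onto. On $X_0$ the sections $s_1$ of $\cL$ and $s_2$ of $\cL'$ have no common zero, by (T1) and Lemma \ref{matching}. The same then holds on $X_\tau$, where $\cL'=\cL$.
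\end{proof}

\begin{proposition}\label{noglue}
In case (I), for small $\tau>0$, there is no nonzero solution in $V_{k-1}$ on $(X_\tau,P)$ for any spin structure.
\end{proposition}

\begin{proof}
Otherwise there are such solutions for a fixed $\cL$ and a sequence $\tau\to0$. They are pairs of sections of $\cL$ that vanish at $P$. Rescale them by positive numbers so that a subsequence converges to a nonzero pair on $X_0$.

Since $L_0$ is trivial, the limit pair vanishes on the spine, and hence at the nodes. On some tail it is therefore a nonzero pair in $V_{k_i-1}$. The period equations on that tail, divided by $\tau^{2k_i-1}$, pass to the limit. This contradicts (T2).
\end{proof}

\subsection{Proofs of the remaining results}

\begin{proof}[Proof of Main Theorem C(2)]
Write $N=3p-j$ with $0\le j\le p/2$. Attach $j$ tails of genus two and $p-2j$ tails of genus one to a sphere. Then $k=1+3j+2(p-2j)$, so $p-1+k=N$.

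Fix a small $\tau>0$. The regular immersed solution of Proposition \ref{glue} persists near $(X_\tau,P)$. The conclusion of Proposition \ref{noglue} also persists, because the spaces $V_{k-1}$ form a vector bundle and the equations are homogeneous. By \eqref{deg}, $\delta(R,P)=N$ on a neighborhood of $(X_\tau,P)$.
\end{proof}

\begin{proof}[Proof of Main Theorem A(2)]
For even $p$, project to $\cM_p$ the open set of Main Theorem C(2) with $N=5p/2$.

For $p=2m+1$, use a spine of type (II). Then $p-1+k=5m+2=\lfloor5p/2\rfloor$. By Proposition \ref{glue} and the implicit function theorem, every curve near $X_\tau$ has an immersed solution in $V_k$ for a suitable point $P$.
\end{proof}

\section{An Extension of the Method: Embedded Surfaces}

The count in \S4.5 improves whenever the polar parts are restricted. The most important restriction comes from embeddedness.

\begin{thmD}
Let $p\ge2$. For almost every $R\in\cM_p$, every complete embedded minimal surface of finite total curvature with conformal compactification $R$ has at least $6p-4$ ends.
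\end{thmD}

\begin{proof}
The ends of an embedded surface are parallel and have $d_j=1$. Its residues are then parallel to the limit normal, and they are not all zero, since the surface is not flat. In particular $n\ge2$. Since the genus is positive, some period of $\Phi$ is not parallel to the limit normal \cite{LR,PR1}.

Repeat the proof of Theorem \ref{lower} for the semianalytic set of all zero-free triples with these properties. Dilations now change the lengths of the residues, so the orbits have dimension at least $2D+3$. With $D=n$, the bound \eqref{parallel} improves to $n-2$.

Suppose that $n-2<6p-6$ and that these triples cover a set of positive measure in $\cM_p$. Then Main Theorem B shows that one of them is elementary. Its vectors $c_i$ are linear combinations of its residues, so all its periods are parallel to the limit normal. This is a contradiction.
\end{proof}

\begin{remark}
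The Hoffman--Meeks conjecture \cite{HK} asserts that such a surface has at most $p+2$ ends. Together with Theorem D, it would imply that almost no compact Riemann surface of genus $p\ge2$ underlies a complete embedded minimal surface of finite total curvature.

We do not know whether the bound $3p$ holds for every pointed curve. Nor do we know whether $\delta(R)$, where the punctures may be chosen freely, equals $\lfloor5p/2\rfloor$ almost everywhere.
\end{remark}

\begin{thebibliography}{BCGGM}

\bibitem[ACGH]{ACGH} E. Arbarello, M. Cornalba, P. Griffiths and J. Harris, \emph{Geometry of Algebraic Curves I}, Springer, 1985.

\bibitem[And]{And} Y. Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. \textbf{82} (1992), 1--24.

\bibitem[AP]{AP} M. Artebani and G. P. Pirola, \emph{Algebraic functions with even monodromy}, Proc. Amer. Math. Soc. \textbf{133} (2005), 331--341.

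\bibitem[BCFN]{BCFN} D. Bl\'azquez-Sanz, G. Casale, J. Freitag and J. Nagloo, \emph{A differential approach to Ax--Schanuel, I}, arXiv:2102.03384.

\bibitem[BCGGM]{BCGGM} M. Bainbridge, D. Chen, Q. Gendron, S. Grushevsky and M. M\"oller, \emph{Strata of $k$-differentials}, Algebr. Geom. \textbf{6} (2019), 196--233.

\bibitem[Blo]{Blo} D. Blo\ss, \emph{Elliptische Funktionen und vollst\"andige Minimalfl\"achen}, thesis, Freie Universit\"at Berlin, 1989.

\bibitem[BT]{BT} B. Bakker and J. Tsimerman, \emph{Functional transcendence of periods and the geometric Andr\'e--Grothendieck period conjecture}, arXiv:2208.05182.

\bibitem[CG]{CG} C. C. Chen and F. Gackstatter, \emph{Elliptische und hyperelliptische Funktionen und vollst\"andige Minimalfl\"achen vom Enneperschen Typ}, Math. Ann. \textbf{259} (1982), 359--369.

\bibitem[Cor]{Cor} M. Cornalba, \emph{Moduli of curves and theta-characteristics}, in Lectures on Riemann Surfaces (Trieste, 1987), World Scientific, 1989, 560--589.

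\bibitem[Del]{Del} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES \textbf{40} (1971), 5--57.

\bibitem[Ej]{Ej} N. Ejiri, \emph{A generating function of a complex Lagrangian cone in $\mathbf H^n$}, preprint.

\bibitem[FS]{FS} S. Fujimori and T. Shoda, \emph{Minimal surfaces with two ends which have the least total absolute curvature}, Pacific J. Math. \textbf{282} (2016), 107--144.

\bibitem[GK]{GK} F. Gackstatter and R. Kunert, \emph{Konstruktion vollst\"andiger Minimalfl\"achen von endlicher Gesamtkr\"ummung}, Arch. Rational Mech. Anal. \textbf{65} (1977), 289--297.

\bibitem[HK]{HK} D. Hoffman and H. Karcher, \emph{Complete embedded minimal surfaces of finite total curvature}, in Geometry V, Encyclopaedia Math. Sci. \textbf{90}, Springer, 1997.

\bibitem[KS]{KS} R. Kusner and N. Schmitt, \emph{The spinor representation of surfaces in space}, arXiv:dg-ga/9610005.

\bibitem[Lop]{Lop} F. J. L\'opez, \emph{The classification of complete minimal surfaces with total curvature greater than $-12\pi$}, Trans. Amer. Math. Soc. \textbf{334} (1992), 49--74.

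\bibitem[LR]{LR} F. J. L\'opez and A. Ros, \emph{On embedded complete minimal surfaces of genus zero}, J. Differential Geom. \textbf{33} (1991), 293--300.

\bibitem[Mum]{Mum} D. Mumford, \emph{Varieties defined by quadratic equations}, in Questions on Algebraic Varieties (C.I.M.E., 1969), Cremonese, 1970, 29--100.

\bibitem[Oss]{Oss} R. Osserman, \emph{A Survey of Minimal Surfaces}, 2nd edition, Dover, 1986.

\bibitem[Pir]{Pir} G. P. Pirola, \emph{Algebraic curves and non rigid minimal surfaces in the Euclidean space}, Pacific J. Math. \textbf{183} (1998), 333--357.

\bibitem[PR1]{PR1} J. P\'erez and A. Ros, \emph{Some uniqueness and nonexistence theorems for embedded minimal surfaces}, Math. Ann. \textbf{295} (1993), 513--525.

\bibitem[PR2]{PR2} J. P\'erez and A. Ros, \emph{The space of properly embedded minimal surfaces with finite total curvature}, Indiana Univ. Math. J. \textbf{45} (1996), 177--204.

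\bibitem[S]{S} K. Sato, \emph{Construction of higher genus minimal surfaces with one end and finite total curvature}, T\^ohoku Math. J. \textbf{48} (1996), 229--246.

\bibitem[SZ]{SZ} J. Steenbrink and S. Zucker, \emph{Variation of mixed Hodge structure I}, Invent. Math. \textbf{80} (1985), 489--542.

\bibitem[Tra]{Tra} M. Traizet, \emph{An embedded minimal surface with no symmetries}, J. Differential Geom. \textbf{60} (2002), 103--153.

\bibitem[Two]{Two} \emph{On the existence of two-ended minimal surfaces with least total curvature}, preprint, arXiv:2612.46253.

\bibitem[WW]{WW} M. Weber and M. Wolf, \emph{Minimal surfaces of least total curvature and moduli spaces of plane polygonal arcs}, Geom. Funct. Anal. \textbf{8} (1998), 1129--1170.

\bibitem[Ya]{Ya} K. Yang, \emph{Minimal immersions of punctured compact Riemann surfaces in $\mathbf R^3$}, Proc. Amer. Math. Soc. \textbf{113} (1991), 809--816.

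\end{thebibliography}

\end{document}
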